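# Dimensions of Julia sets of entire functions without multiply connected wandering domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a transcendental entire function with no multiply connected Fatou component. We prove that its Julia set has packing dimension 2, and that it has Hausdorff dimension 2 if $f$ has finite order. More generally, we obtain the sharp lower bound for the Hausdorff dimension in terms of the growth of $f$. Nothing is assumed about singular values, zeros or regularity of growth. We also construct a transcendental entire function whose Julia set is connected and has Hausdorff dimension 1.

## 1. Introduction

Let $f$ be a transcendental entire function with Julia set $J(f)$, escaping set $I(f)$ and maximum modulus $M(r)$. The fast escaping set is
$$A(f)=\{z:\ \text{for some } l\ge0,\ |f^{n+l}(z)|\ge M^n(R)\text{ for all }n\}\subset I(f),$$
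where $R$ is any sufficiently large number. See [BR] for a survey. Put
$$q(f)=\max\Big\{1,\ \limsup_{r\to\infty}\frac{\log\log\log M(r)}{\log\log r}\Big\}\in[1,\infty].$$
Functions of finite order have $q(f)=1$.

### Previous results

Consider first the Eremenko–Lyubich class $\mathcal B$ of functions with a bounded set of singular values. These functions have no multiply connected Fatou components. For $f\in\mathcal B$ the following are known.

- If $f$ has finite order, then $\dim_H J(f)=2$ (Barański [Ba] and Schubert [Sc], extending McMullen [Mc]).
- More generally, $\dim_H J(f)\ge 1+1/q(f)$ (Bergweiler, Karpińska and Stallard [BKS]). Stallard's examples [St2] show that this is sharp.
- One always has $\dim_P J(f)=2$ (Rippon and Stallard [RS]) and $\dim_H J(f)>1$ (Stallard [St1]).

The methods extend to functions with a logarithmic tract. Beyond that setting, further hypotheses have been needed.

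- Bergweiler and Karpińska [BK] proved that $\dim_H(I(f)\cap J(f))=2$ if $a\log M(r)\le\log M(cr)\le b\log M(r)$ for large $r$, with constants $a,b,c>1$.
- Sixsmith [Si] proved that $\dim_H A(f)=2$ for a family of functions of genus zero whose zeros lie in a sector smaller than a half-plane.
- Bergweiler [Be1] proved that $\dim_P(I(f)\cap J(f))=2$ if there is no multiply connected Fatou component and $\log\log M(r)/\log\log r\to\infty$.

In the other direction, Bishop [Bi] constructed a transcendental Julia set of Hausdorff and packing dimension 1. His functions, and the later examples in [Bu, BL, Zha], have multiply connected Fatou components. Their Julia sets are therefore disconnected.

This leaves the problem of which of the theorems for $\mathcal B$ hold for all functions without multiply connected Fatou components. We show that all of them do, except for the strict inequality $\dim_HJ(f)>1$, which fails.

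### New results

**Theorem 1.** *For every transcendental entire function $f$ there is a compact set $X\subset A(f)$ with*
$$\dim_P X=2\qquad\text{and}\qquad \dim_H X\ge 1+\frac1{q(f)}\quad\text{if } q(f)<\infty.$$
*If $f$ has no multiply connected Fatou component, then $X\subset J(f)$.*

**Corollary.** *Every transcendental entire function satisfies $\dim_P I(f)=2$, and either has a multiply connected Fatou component or satisfies $\dim_PJ(f)=2$. If $f$ has finite order, the same statements hold for the Hausdorff dimension.*

Dimension 2 cannot be improved to positive area, for any positive order [BCu].

**Theorem 2.** *Let $h$ be a continuous increasing gauge function with $h(t)/t\to0$ as $t\to0$. There is a transcendental entire function $f$ such that all Fatou components are bounded and simply connected, $J(f)$ is connected in $\mathbb C$, and $J(f)$ has zero Hausdorff $h$-measure.*

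*In particular, there is a connected transcendental Julia set with $\dim_HJ(f)=1$ and $\dim_PJ(f)=2$.*

### Method

The proof of Theorem 1 starts from the idea used by Bergweiler and Chyzhykov [BCh] to obtain positive area for functions of completely regular growth. They estimate $f'/f$ outside small discs, deduce that $\log f$ is univalent on discs of radius a large multiple of $|f/f'|$, and pull back using Koebe's theorem. Logarithmic derivative estimates also underlie [BK, Be1].

We remove the regularity assumptions in two steps. First, we normalise by the derivative of the convex function $\log M(e^x)$, on intervals where this derivative at most doubles. There the estimates hold with absolute constants. (This derivative is used for logarithmic tracts in [BKS], and the choice of intervals is a form of the Borel–Nevanlinna lemma.) Second, we choose orbits at random and use convexity to show that they almost surely avoid intervals that are too short.

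Theorem 2 uses inductive Runge approximation, as introduced in dynamics by Eremenko and Lyubich [EL]. It also uses high powers $(z/r)^n$, as in [Bi], and keeps the set of bounded orbits small, as in [Be2].

We write $D(a,r)$ for an open disc. In Sections 2 and 3, the letters $c$ and $C$ denote positive absolute constants that may change from line to line.

## 2. Inverse branches

Let $Q=\{w:|\operatorname{Re}w|\le1,\ |\operatorname{Im}w|\le1\}$.

**Lemma 1.** *There is an absolute constant $N_0$ with the following property. Let $g$ be entire and $N\ge N_0$. Suppose that $v=N^{-1}\log|g|$ satisfies*
$$v(0)\ge1,\qquad v\le18\ \text{ on } D(0,8),\qquad v\le0\ \text{ on the line }\operatorname{Re}w=-1.$$
*Then there are at least $cN^2$ points $w\in Q$ with $v(w)>1/2$ for which the discs $D(w,1000/N)$ are pairwise disjoint and have the following properties:*

- *$cN\le|g'/g|\le CN$ on the disc;*
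- *each branch of $\log g$ is univalent on the disc, and its image contains $D(\log g(w),15)$.*

*Moreover, $g$ takes each value $y\in[2,e^{18N}]$ at most $CN$ times in $D(0,2)$.*

*Proof.* Let $w_1,\dots,w_n$ be the zeros of $g$ in $D(0,4)$, counted with multiplicity. Jensen's formula gives $n\le CN$. Let $b$ be the Blaschke product for $D(0,4)$ with these zeros. The function $18N-\log|g/b|$ is nonnegative and harmonic in $D(0,4)$, and is at most $17N$ at $0$. By Harnack's inequality its gradient is at most $CN$ on $D(0,3)$.

Put $L=g'/g$ and $S(w)=\sum_i|w-w_i|^{-1}$. The poles of $b$ lie outside $D(0,4)$, so for an absolute constant $C_0$,
$$|L|\le S+C_0N\quad\text{on }D(0,3).\tag{1}$$
Minkowski's inequality gives $\|S\|_{L^{3/2}(Q)}\le CN$. We can therefore fix an absolute constant $C_1\ge C_0$ so large that
$$\int_{Q\cap\{S>C_1N\}}|L|\le 2(C_1N)^{-1/2}\int_QS^{3/2}\le \frac N4.\tag{2}$$
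All integrals here are with respect to area.

The function $v^*=\max(v-\frac12,0)$ is subharmonic and locally Lipschitz, and it vanishes on the left side of $Q$. The sub-mean value inequality on $D(0,1)$ and integration along horizontal segments give
$$\frac\pi2\le\int_Qv^*\le2\int_Q|\nabla v^*|=\frac2N\int_{Q\cap\{v>1/2\}}|L|.\tag{3}$$
The part of $Q$ where $|L|<N/16$ contributes at most $N/4$ to $\int|L|$. By (2) and (3), the set
$$E=\{w\in Q:\ v>\tfrac12,\ |L|\ge N/16,\ S\le C_1N\}$$
satisfies $\int_E|L|\ge N/4$. Since $|L|\le2C_1N$ on $E$, the area of $E$ is at least $1/(8C_1)$.

Remove from $E$ the discs $D(w_i,N^{-2/3})$, whose total area is $O(N^{-1/3})$. For large $N$ the remaining set $E'$ has area at least $c$.

Let $w\in E'$. On $D(w,\frac12N^{-2/3})$ we have $S\le2S(w)$, so $|L|\le CN$ there by (1). Cauchy's estimate shows that on $D(w,1000/N)$, for large $N$,
$$|L-L(w)|\le CN^{2/3}\le\tfrac12|L(w)|.$$
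This gives the bounds for $|L|$. It also gives $\operatorname{Re}(L/L(w))>0$, so $\log g$ is univalent on this disc by the Noshiro–Warschawski criterion. By Koebe's one-quarter theorem, the image contains the disc of radius $1000/64>15$ about $\log g(w)$. A maximal $(2000/N)$-separated subset of $E'$ has at least $cN^2$ points, which proves the first assertion.

For the last assertion, note that $|g(-1)-y|\ge1$ and that $|g-y|\le2e^{18N}$ on $D(-1,7)$. By Jensen's formula, $g-y$ has at most $CN$ zeros in $D(-1,3)\supset D(0,2)$. ∎

Now let $f$ be transcendental entire. Put $B(x)=\log M(e^x)$, and let $\nu$ be the right derivative of $B$. The function $B$ is convex and $B(x)/x\to\infty$. Hence $\nu$ is nondecreasing and tends to $\infty$.

Fix a large integer $m_0$. For integers $m\ge m_0$ and $i\ge1$, consider the open interval
$$W=\operatorname{int}\{x\in[m,m+1]:\ 2^i\le\nu(x)<2^{i+1}\}.$$
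Write $\delta_W$ for its length and put $\nu_W=2^i$. We call $W$ a *window of level $m$* if
$$\delta_W\ge i^{-2}=(\log_2\nu_W)^{-2}.\tag{4}$$
Distinct windows are disjoint.

Since $\sum i^{-2}<\infty$, we can take $m_0$ so large that the windows of each level $m\ge m_0$ have total length $\ell_m\ge1/2$. We also require that $\delta_W\nu_W/16$ is large for every window, in particular at least $N_0$, and that $B(x)\ge2x$ for $x\ge m_0$. Finally, by the monotonicity of $\nu$, for large $m_0$ every window of level $m$ satisfies
$$\sup B(W)\le B(0)+2\nu_W(m+1)\le3m\nu_W.\tag{5}$$

For an integer $j$, put $D_j=D(j,10)$.

**Lemma 2.** *For each window $W=(a,a+\delta)$ there is a finite family $\Phi_W$ of univalent maps $\varphi:D_{j(\varphi)}\to\mathbb C$, with $j(\varphi)\in\mathbb Z$, such that:*

(a) *$f(e^{\varphi(\zeta)})=e^\zeta$ and $c\le\nu_W|\varphi'(\zeta)|\le C$ for $\zeta\in D_{j(\varphi)}$.*

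(b) *The images of these maps are pairwise disjoint and lie in*
$$R_W=\{\zeta:\ a+\delta/4\le\operatorname{Re}\zeta\le a+3\delta/4,\ |\operatorname{Im}\zeta|\le4\}.$$

(c) *$\#\Phi_W\ge c(\delta\nu_W)^2$.*

(d) *$j(\varphi)\in B(W)$, and each integer equals $j(\varphi)$ for at most $C\delta\nu_W$ maps $\varphi\in\Phi_W$.*

*Proof.* Put $x_0=a+\delta/2$, $\eta=\delta/16$ and $N=\eta\nu_W$. Choose $\zeta_0$ with $\operatorname{Re}\zeta_0=x_0$, $|\operatorname{Im}\zeta_0|\le\pi$ and $\log|f(e^{\zeta_0})|=B(x_0)$. Since $\nu_W\le\nu\le2\nu_W$ on $W$, the function
$$g(w)=e^{-B(x_0-\eta)}f(e^{\zeta_0+\eta w})$$
satisfies the hypotheses of Lemma 1.

For each point $w$ given by that lemma, choose a branch $\Lambda$ of $\log g+B(x_0-\eta)$ on $D(w,1000/N)$ with $|\operatorname{Im}\Lambda(w)|\le\pi$. Let $j=\lfloor\operatorname{Re}\Lambda(w)\rfloor$. Then $|\Lambda(w)-j|<4$, so the image of $\Lambda$ contains $D_j$. Define $\varphi=\zeta_0+\eta\Lambda^{-1}$ on $D_j$. Properties (a)–(c) follow from Lemma 1, since $D(w,1000/N)\subset D(0,2)$.

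We have $B(x_0-\eta)+N/2-1\le j\le B(x_0+\eta)$, so $j\in B(W)$. Different maps with the same $j$ give different solutions $\Lambda^{-1}(j)\in D(0,2)$ of the equation $g=e^{j-B(x_0-\eta)}$. The last assertion of Lemma 1 now gives (d). ∎

## 3. Proof of Theorem 1

We use the mass distribution principle in the following form [Fa, Proposition 2.3]. Let $\mu$ be a Borel probability measure on a compact set $Y$. If
$$\liminf_{r\to0}\frac{\log\mu(D(\xi,r))}{\log r}\ge t\quad\text{for $\mu$-almost every }\xi,$$
then $\dim_HY\ge t$. The same hypothesis with $\limsup$ gives $\dim_PY\ge t$.

### 3.1. A random orbit

Start with $m_0$. Given $m_k$, choose a window $W_k$ of level $m_k$, giving the window $W$ probability $\delta_W/\ell_{m_k}$. Then choose $\varphi_k$ uniformly from $\Phi_{W_k}$ and put $m_{k+1}=j(\varphi_k)$. Write
$$\delta_k=\delta_{W_k},\qquad \nu_k=\nu_{W_k},\qquad P_k=\nu_0\cdots\nu_{k-1},\qquad \Psi_k=\varphi_0\circ\dots\circ\varphi_{k-1}.$$
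The map $\Psi_k$ is defined and univalent on $D_{m_k}$, because $R_W\subset D(m,5)$ for every window $W$ of level $m$. By Lemma 2(b), different sequences of the first $k$ choices give disjoint sets $\Psi_k(D_{m_k})$.

By Lemma 2(d), we have $m_k\ge M_k:=B^k(m_0)$, where $B^k$ is the $k$-th iterate. Since $B(x)/x\to\infty$, we have $M_k^{1/k}\to\infty$. Also $\nu_k\to\infty$, so $C^k=P_k^{o(1)}$.

By Lemma 2(a), the diameter of $\Psi_k(D_{m_k})$ tends to zero. Thus the nested compact sets $\Psi_k(\overline{D}(m_k,5))$ intersect in a single point $\xi$. Let $Y$ be the compact set of all such points, let $\mu$ be the distribution of $\xi$, and put $X=\exp Y$. The sets $X$ and $Y$ have the same dimensions.

The point $\xi_k=\Psi_k^{-1}(\xi)$ lies in $R_{W_k}$, and $f^k(e^\xi)=e^{\xi_k}$. Hence
$$|f^k(e^\xi)|\ge e^{M_k}=M^k(e^{m_0}),$$
and so $X\subset A(f)$.

Suppose that $e^\xi$ lies in the Fatou set. Then so does $\exp\Psi_k(D_{m_k})$ for large $k$, and hence so does its image $\exp D_{m_k}$ under $f^k$. This image contains the circle $|z|=e^{m_k}$, which surrounds a point of $J(f)$ when $k$ is large. So $f$ has a multiply connected Fatou component. This proves the last assertion of the theorem.

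### 3.2. Packing dimension

Let $d_k=|\Psi_k'(\xi_k)|$, and let $\pi_k$ be the probability of the first $k$ choices leading to $\xi$. Lemma 2, (4) and (5) give, for every $\xi\in Y$,
$$d_k=P_k^{-1+o(1)},\qquad \pi_k\le\prod_{i<k}\frac{C}{\delta_i\nu_i^2}=P_k^{-2+o(1)},\qquad m_k\le 3^km_0P_k=P_k^{1+o(1)}.\tag{6}$$
By Koebe's theorem,
$$D(\xi,sd_k/4)\subset\Psi_k(D(\xi_k,s))\qquad\text{for }0<s\le1.\tag{7}$$
Taking $s=1$ gives $\mu(D(\xi,d_k/4))\le\pi_k\le d_k^{2-o(1)}$. Hence $\dim_PY=2$.

### 3.3. Short windows are avoided

Assume now that $q=q(f)<\infty$.

**Lemma 3.** *If $\beta>q-1$, then almost surely $\delta_k\ge m_k^{-\beta}$ for all large $k$.*

*Proof.* We first show that there is an absolute constant $C_2$ such that
$$\operatorname{Prob}(m_k=j)\le \frac{m_0C_2^k}{j}\qquad\text{for all }k\ge0,\ j\ge m_0.\tag{8}$$
This is clear for $k=0$. Since $B$ is strictly increasing, $j$ belongs to $B(W)$ for at most one window $W$. If there is no such window, then $\operatorname{Prob}(m_{k+1}=j)=0$. Otherwise let $m$ be the level of $W$. The induction hypothesis, Lemma 2(c),(d) and (5) give
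$$\operatorname{Prob}(m_{k+1}=j)\le\frac{m_0C_2^k}{m}\cdot2\delta_W\cdot\frac{C\delta_W\nu_W}{c(\delta_W\nu_W)^2}=\frac{2C}{c}\cdot\frac{m_0C_2^k}{m\nu_W}\le\frac{6C}{c}\cdot\frac{m_0C_2^k}{j}.$$
This proves (8).

Let $K_m$ be the number of windows of level $m$. Then $K_m\le2+\log_2(\nu(m+1)/\nu(m))$. Choose $q'$ with $q<q'<\beta+1$. For large $x$, convexity gives $\nu(x+1)\le B(x+2)$, and the definition of $q$ gives $\log B(x)\le x^{q'}$. Hence $\sum_{m_0\le m\le x}K_m=O(x^{q'})$. Using (8) and summing over dyadic blocks, we obtain
$$\operatorname{Prob}(\delta_k<m_k^{-\beta})\le2m_0C_2^k\sum_{m\ge M_k}K_m\,m^{-1-\beta}=O\big(C_2^kM_k^{\,q'-1-\beta}\big).$$
This is summable because $M_k^{1/k}\to\infty$. The Borel–Cantelli lemma completes the proof. ∎

### 3.4. Hausdorff dimension

Fix $1<t<1+1/q$. Choose $\beta>q-1$ with $\beta(t-1)<2-t$, and let $\xi$ satisfy the conclusion of Lemma 3. For small $r>0$, let $k$ be the largest index with $r\le d_k/4$, and write $r=sd_k/4$. Then $c/\nu_k\le s\le1$ by Lemma 2(a).

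By (7) we have $\mu(D(\xi,r))\le\pi_k\theta$. Here $\theta$ is the total conditional probability of those choices $(W,\varphi)$ at level $m_k$ for which the image of $\varphi$ meets $D(\xi_k,s)$. We claim that
$$\theta\le C\min\{s,\ s^2/\delta_k\}.\tag{9}$$

First consider $W=W_k$. The images of the maps in $\Phi_W$ are disjoint, with diameter at most $C/\nu_k$ and area at least $c/\nu_k^2$. So at most $C(s\nu_k)^2$ of them meet the disc. Each has probability at most $C/(\delta_k\nu_k^2)$, and the window itself has probability at most $2\delta_k$. Its contribution is therefore at most
$$C\min\{\delta_k,s^2/\delta_k\}\le C\min\{s,s^2/\delta_k\}.$$

By Lemma 2(b), a window $W\ne W_k$ can contribute only if $s\ge\delta_k/4$ and $s\ge\delta_W/4$. All such windows lie within distance $5s$ of $\operatorname{Re}\xi_k$. Together they contribute at most $20s$, and in this case $20s\le80s^2/\delta_k$. This proves (9).

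Since $1<t<2$, (9) gives $\theta\le Cs^t\delta_k^{1-t}$. By (6) and Lemma 3,
$$\frac{\mu(D(\xi,r))}{r^t}\le C\pi_kd_k^{-t}m_k^{\beta(t-1)}\le P_k^{\,t-2+\beta(t-1)+o(1)}\to0\qquad(r\to0).$$
Thus $\dim_HY\ge t$. Letting $t\to1+1/q$ proves Theorem 1. ∎

## 4. Proof of Theorem 2

We divide most of the plane into slit annuli, which will lie in the Fatou set. They are separated by thin walls around a ray and a sequence of circles. Put
$$r_k=10^{k+1},\qquad \Gamma=[0,\infty)\cup\bigcup_{k\ge0}\{|z|=r_k\},\qquad T_j=D(-r_j/2,\ r_j/10)\quad(j\ge1).$$

For a nonconstant polynomial $p$ and compact sets $A,E$, define
$$\Sigma(p;A,E)=\sup_{w\in E}\ \sum_{z\in A,\ p(z)=w}\frac1{|p'(z)|}\in[0,\infty].$$
A strict finite upper bound for $\Sigma(p;A,E)$ persists under perturbations of $p$ that are uniformly small near $A$. Indeed, suppose that $p_n\to p$ near $A$ and $w_n\to w$ in $E$. The solutions of $p=w$ in $A$ are simple. By Hurwitz's theorem, the upper limit of the sums for $(p_n,w_n)$ is at most the sum for $(p,w)$.

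### 4.1. Adding one slit annulus

**Lemma 4.** *Let $0<\rho<\rho+\varepsilon<r-\varepsilon$ and $H\ge2R>0$. Let $p$ be a polynomial with $|p|>H$ on $\rho\le|z|\le\rho+\varepsilon$. Put*
$$V=\{z:\ \rho+\varepsilon\le|z|\le r-\varepsilon,\ \operatorname{dist}(z,[0,\infty))\ge\varepsilon\}.$$
*There are an integer $s\ge1$ and, for all large $n$, polynomials $g_n$ and radii $\rho'_n\in(r-\varepsilon,r)$ such that:*

(a) *$g_n\to p$ uniformly in a neighbourhood of $\overline D(0,\rho)$.*

(b) *$g_n(V)\subset T_{sn}$.*

(c) *$\min_{|z|=\rho_n'}|g_n(z)|\to\infty$.*

(d) *$\Sigma\big(g_n;\{\rho\le|z|\le r\},\overline D(0,R)\big)\le4r/H$.*

*Proof.* Let $\sigma_i=\rho+i\varepsilon/4$ for $i=1,2,3$. Choose $s$ with $10^s>r/\sigma_1$, and put $\tau=10^{-s-1}$ and $c_n=-5\cdot10^{sn}$. Thus $c_n$ is the centre of $T_{sn}$.

The compact sets $\overline D(0,\sigma_3)$ and $V$ are disjoint, and their union has connected complement. By Runge's theorem there is a polynomial $U$ with $|U|\le\tau$ on the first set and $|1-U|\le\tau$ on the second. Put
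$$U_n=\sum_{j=n}^{2n}\binom{2n}{j}U^j(1-U)^{2n-j},\qquad b_n=p+c_nU_n.$$
Then $|U_n|\le(8\tau)^n$ on $\overline D(0,\sigma_3)$ and $|1-U_n|\le(8\tau)^n$ on $V$. Hence $b_n\to p$ uniformly on $\overline D(0,\sigma_3)$, and $b_n/c_n\to1$ uniformly on $V$. Also $\deg b_n=O(n)$.

The rational function $G_n(z)=b_n(z)(\sigma_1/z)^n$ has degree $O(n)$. It is nonconstant for large $n$, since it tends to $\infty$ on $|z|=\rho$ and to $0$ on $|z|=\sigma_3$. Its critical values, together with $G_n(0)$ and $G_n(\infty)$, form a set of $O(n)$ points. By comparing areas, we can choose $a_n$ with $1\le|a_n|\le2$ such that $D(a_n,2/n)$ contains none of these points. Define
$$g_n(z)=b_n(z)-a_n(z/\sigma_1)^n=(z/\sigma_1)^n\,(G_n(z)-a_n).$$
Then (a) holds, and (b) follows from the choice of $s$.

Every branch $\psi$ of $G_n^{-1}$ on $D(a_n,2/n)$ is univalent and omits $0$ and $\infty$. Koebe's theorem gives $|\psi'/\psi|\le4n$ on $\overline D(a_n,1/n)$. In particular,
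$$|G_n(z)-a_n|\le1/n\quad\Longrightarrow\quad|zG_n'(z)|\ge1/(4n).\tag{10}$$

Moreover, $\log|\psi|$ varies by at most $8n^{-2}$ on $\overline D(a_n,n^{-3})$. There are $O(n)$ branches, so the set $\{\log|z|:|G_n(z)-a_n|\le n^{-3}\}$ has measure $O(1/n)$. Choose $\rho_n'\in(r-\varepsilon,r)$ with $\log\rho'_n$ outside this set. Then $|g_n|\ge n^{-3}((r-\varepsilon)/\sigma_1)^n$ on $|z|=\rho'_n$, which proves (c).

To prove (d), let $|w|\le R$ and $g_n(z)=w$. All estimates below are uniform in $w$.

If $\sigma_2\le|z|\le r$, then $|G_n(z)-a_n|\le R(\sigma_1/\sigma_2)^n\le1/n$ for large $n$. By (10),
$$|zg_n'(z)|=|nw+(z/\sigma_1)^nzG_n'(z)|\ge\frac{(\sigma_2/\sigma_1)^n}{4n}-nR.$$
There are $O(n)$ such solutions, so they contribute $o(1)$ to the sum.

If $\rho\le|z|<\sigma_2$, then for large $n$,
$$|zg_n'(z)|=|zb_n'(z)-n(b_n(z)-w)|\ge n(H-R)-O(1)\ge nH/3.$$
By Rouché's theorem there are exactly $n$ solutions in $|z|<\sigma_2$, counted with multiplicity. So the solutions in this case contribute at most $3r/H$. This proves (d). ∎

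### 4.2. The inductive conditions

We construct polynomials $p_k$, weights $1=\omega_0=\omega_1\le\omega_2\le\cdots$, and numbers $\varepsilon_k,\rho_k$ with
$$0<\varepsilon_0<1,\qquad 0<\varepsilon_k\le\varepsilon_{k-1}/2,\qquad\rho_0=r_0,\qquad r_k-\varepsilon_{k-1}<\rho_k<r_k\quad(k\ge1).$$
Put $\Delta_k=\overline D(0,\rho_k)$ and
$$E_k=\{w:\ |w|\le r_{k+2},\ \operatorname{dist}(w,\Gamma)\le\varepsilon_k\}.$$
Let $A_0=\Delta_0$, $V_0=\emptyset$ and $L_0=1$. For $k\ge1$, let
$$A_k=\{\rho_{k-1}\le|z|\le\rho_k\},\qquad L_k=r_k+1+\max_{\Delta_{k-1}}|p_{k-1}|,$$
$$V_k=\{z:\ \rho_{k-1}+\varepsilon_{k-1}\le|z|\le r_k-\varepsilon_{k-1},\ \operatorname{dist}(z,[0,\infty))\ge\varepsilon_{k-1}\}.$$
Finally, put
$$H_k=\max\{2^{k+6}r_{k+2}\,\omega_{k+1},\ L_k^{k+2}\}.$$

For $j\ge1$ these definitions give $T_j\subset V_j\subset A_j$. They also show that every $z\in A_j\setminus V_j$ satisfies
$$\operatorname{dist}(z,\Gamma\cup\Delta_{j-1})\le\varepsilon_{j-1},\qquad\text{and, if }j\ge2,\quad\operatorname{dist}(z,\Gamma)\le\varepsilon_{j-2}.\tag{11}$$

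We use four conditions on a function $p$:

- $(\mathrm I_k)$: $\ \Sigma(p;A_k,\overline D(0,r_{k+1}))<2^{-k-2}/\omega_k$.
- $(\mathrm{II}_k)$: $\ p(V_k)\subset\bigcup_{j>k}T_j$.
- $(\mathrm{III}_k)$: $\ |p|>H_k$ on $\partial\Delta_k$.
- $(\mathrm{IV}_k)$: $\ \Sigma(p;\Delta_k,E_k)<\omega_{k+2}/(4\omega_k)$.

Each is stable under perturbations that are uniformly small near $\Delta_k$.

At the start of stage $l$, we have chosen $p_k$ and $\rho_k$ for $k\le l$, $\varepsilon_k$ for $k<l$, and $\omega_k$ for $k\le l+1$. The induction hypothesis is that $p_l$ satisfies $(\mathrm I_k)$–$(\mathrm{III}_k)$ for $k\le l$ and $(\mathrm{IV}_k)$ for $k<l$, and has no critical value on $\Gamma$. For $l=0$, take $p_0(z)=\lambda z$ with $\lambda$ large.

**Lemma 5.** *Under the induction hypothesis, the set $K=\{z:p_l^n(z)\in\Delta_l\text{ for all }n\ge0\}$ has zero length.*

*Proof.* Write $p=p_l$. The set $K$ is compact and forward invariant. By $(\mathrm{III}_l)$ it lies in the interior of $\Delta_l$. By the conditions $(\mathrm{II}_k)$, every point of $V_1\cup\dots\cup V_l$ eventually leaves $\Delta_l$, so $K$ misses these sets.

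For $z\in K$, put $\omega(z)=\omega_k$, where $k$ is least with $z\in A_k$. Let $w\in K$, and let $j$ be least with $w\in A_j$. We estimate $\sum\omega(z)/|p'(z)|$ over the preimages $z\in K$ of $w$.

For $k\ge j-1$ we have $|w|\le r_{k+1}$, so the preimages in $A_k$ contribute at most $2^{-k-2}$ by $(\mathrm I_k)$. If $j\ge2$, then $w\in E_{j-2}$ by (11), so the preimages in $\Delta_{j-2}$ contribute at most $\omega_j/4$ by $(\mathrm{IV}_{j-2})$. The sum is therefore at most $\frac12+\frac14\omega_j\le\frac34\omega(w)$. Iterating gives
$$\sum_{z\in K,\ p^n(z)=w}\frac1{|(p^n)'(z)|}\le\omega_l\Big(\frac34\Big)^n\qquad(w\in K).\tag{12}$$

In particular, $p$ is uniformly expanding on $K$. Hence there is $\delta>0$ with the following property. For $z\in K$ and $n\ge1$, the branch $\psi$ of $p^{-n}$ taking $p^n(z)$ to $z$ is univalent on $D(p^n(z),4\delta)$, and $p^i\circ\psi$ maps this disc into $\Delta_l$ for $0\le i\le n$.

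Cover $K$ by finitely many discs $D(w_a,\delta)$ with $w_a\in K$. If $p^n(z)\in D(w_a,\delta)$, then $\psi$ is univalent on $D(w_a,3\delta)$, and $\psi(w_a)\in K$. By Koebe's distortion theorem, $z$ lies in the set $\psi(D(w_a,\delta))$ of diameter $O(|\psi'(w_a)|)$. By (12), these sets cover $K$ with total diameter $O((3/4)^n)$. ∎

### 4.3. The inductive step

For an entire function $g$ and $\varepsilon\ge0$, let $Z_l(g,\varepsilon)$ be the set of $z\in\Delta_l$ such that, for every $n\ge1$,
$$z,g(z),\dots,g^{n-1}(z)\in\operatorname{int}\Delta_l\quad\Longrightarrow\quad\operatorname{dist}(g^n(z),\Delta_l\cup\Gamma)\le\varepsilon.$$
Considering the first exit from $\operatorname{int}\Delta_l$ shows that
$$Z_l(p_l,0)\subset K\cup\bigcup_{n\ge0}p_l^{-n}(\partial\Delta_l\cup\Gamma).$$
The last union consists of countably many analytic arcs and points. By Lemma 5, the set $Z_l(p_l,0)$ has $\sigma$-finite length, and hence zero $h$-measure. We can therefore cover it by open discs $D_{l,i}$ with
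$$\operatorname{diam}D_{l,i}<2^{-l},\qquad\sum_ih(\operatorname{diam}D_{l,i})<2^{-l}.\tag{13}$$

For all sufficiently small $\varepsilon>0$,
$$|g-p_l|\le\varepsilon\text{ on }\Delta_l\quad\Longrightarrow\quad Z_l(g,\varepsilon)\subset\bigcup_iD_{l,i}.\tag{14}$$
Otherwise there are $\eta_a\to0$, functions $g_a\to p_l$ uniformly on $\Delta_l$, and points $z_a\in Z_l(g_a,\eta_a)$ converging to a point $z$ outside the open cover. If $z,\dots,p_l^{n-1}(z)$ lie in $\operatorname{int}\Delta_l$, then so do $z_a,\dots,g_a^{n-1}(z_a)$ for large $a$, and $g_a^n(z_a)\to p_l^n(z)$. It follows that $z\in Z_l(p_l,0)$, a contradiction.

Now choose $\varepsilon_l$, subject to the bounds in Section 4.2, so small that:

1. Implication (14) holds with $\varepsilon=\varepsilon_l$.
2. Every entire $g$ with $|g-p_l|\le\varepsilon_l$ on $\Delta_l$ satisfies $(\mathrm{II}_l)$ and $(\mathrm{III}_l)$.
3. We have $|p_l|>H_l$ on $\rho_l\le|z|\le\rho_l+\varepsilon_l$.
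4. The set $E_l$ contains no critical value of $p_l$.

By property 4, $\Sigma(p_l;\Delta_l,E_l)$ is finite. Choose $\omega_{l+2}\ge\omega_{l+1}$ so that $p_l$ satisfies $(\mathrm{IV}_l)$. The number $H_{l+1}$ is now determined.

Apply Lemma 4 with
$$p=p_l,\quad\rho=\rho_l,\quad\varepsilon=\varepsilon_l,\quad r=r_{l+1},\quad R=r_{l+2},\quad H=H_l.$$
Take $n$ large and put $\rho_{l+1}=\rho_n'$. By part (a), $g_n$ satisfies all four conditions for $k\le l$, and $|g_n-p_l|<\varepsilon_l/2$ on $\Delta_l$. Parts (b) and (c) give $(\mathrm{II}_{l+1})$ and $(\mathrm{III}_{l+1})$. Part (d) gives $(\mathrm I_{l+1})$, since $4r_{l+1}/H_l<2^{-l-3}/\omega_{l+1}$.

Since $\Gamma$ has zero area, adding a suitable small constant to $g_n$ moves all its critical values off $\Gamma$ and preserves these properties. Let $p_{l+1}$ be the resulting polynomial. This completes the induction.

### 4.4. The limit function

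The polynomials $p_l$ converge locally uniformly to an entire function $f$, and
$$|f-p_l|\le\sum_{k\ge l}\varepsilon_k/2\le\varepsilon_l\quad\text{on }\Delta_l.$$
So $f$ satisfies $(\mathrm{II}_l)$ and $(\mathrm{III}_l)$ for every $l$. In particular, $|f|>r_l^{l+2}$ on $\partial\Delta_l$ for $l\ge1$, so $f$ is transcendental.

**The Julia set has zero $h$-measure.** The open set $\bigcup_jT_j$ is forward invariant, so it lies in the Fatou set by Montel's theorem. Hence every $V_j$ lies in the Fatou set. By (11), every point of $J(f)$ is within distance $\varepsilon_l$ of $\Delta_l\cup\Gamma$, for each $l$. Since $J(f)$ is forward invariant, (14) gives
$$J(f)\cap\Delta_l\subset Z_l(f,\varepsilon_l)\subset\bigcup_iD_{l,i}.$$
Letting $l\to\infty$ in (13) shows that $J(f)$ has zero $h$-measure.

**No Fatou component meets both boundary circles of any $A_k$ with $k\ge1$.** Otherwise the component contains a polygonal path $\gamma$ joining these circles. We have $|f|\le L_k$ on $\partial\Delta_{k-1}$ and $|f|>L_k^{k+2}$ on $\partial\Delta_k$. So $f(\gamma)$ crosses the annulus $\{L_k\le|z|\le L_k^{k+2}\}$. As $L_k>r_k\ge100$, this annulus contains some $A_j$ with $j>k$. By induction, $f^n(\gamma)$ crosses
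$$\{L_{k_n}\le|z|\le L_{k_n}^{k_n+2}\}$$
for a sequence $k_n\to\infty$.

Let $\Omega$ be the plane with two points of $J(f)$ removed. Its hyperbolic density is at least a constant multiple of $1/(|z|\log|z|)$ near $\infty$. The hyperbolic length of $f^n(\gamma)$ in $\Omega$ is therefore at least a constant multiple of $\log(k_n+2)$, which tends to $\infty$. But each $f^n$ maps the Fatou component into $\Omega$, so these lengths are bounded by the Schwarz–Pick lemma. This is a contradiction.

**The Julia set is connected.** By the previous step, all Fatou components are bounded. Zheng [Zhe] proved that if a transcendental entire function has a multiply connected Fatou component, then its Fatou set contains annuli $\{a_n<|z|<b_n\}$ with $a_n\to\infty$ and $b_n/a_n\to\infty$. Such annuli would contain some $A_k$, so all Fatou components of $f$ are simply connected. Kisaka [Ki] proved that if all Fatou components of a transcendental entire function are bounded and simply connected, then its Julia set is connected in $\mathbb C$. Hence $J(f)$ is connected.

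Finally, take $h(t)=t/\log(1/t)$ near $0$. Then $\dim_HJ(f)\le1$, and equality holds because $J(f)$ is connected and has more than one point. Theorem 1 gives $\dim_PJ(f)=2$. ∎
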